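\documentclass[12pt, reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hD}{\widehat{\mathcal{D}}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\bc}{\mathbf{c}}
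\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{Skein algebras as quantized Coulomb branches in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Allegretti and Shan conjectured that the Kauffman bracket skein algebra of a surface of genus zero with boundary, or its $\Z_2$-invariant part in genus one, is a quantized $K$-theoretic Coulomb branch. Allegretti, Kim, and Shan proved this in genus zero. We prove the whole conjecture, with integer coefficients, and its analog for the closed surface of genus two. When the matter representation is not of cotangent type, we define the quantized Coulomb branch by gluing Braverman--Finkelberg--Nakajima algebras of Levi subgroups. We show that for every pants decomposition of a surface of any genus~$g$, it is the $\Z_2^g$-invariant part of the skein algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
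\tableofcontents

\section{Introduction}

There are two natural ways to quantize the $\mathrm{SL}_2$-character variety of a surface. The first is topological and produces the Kauffman bracket skein algebra. The second comes from physics. A pants decomposition of the surface determines a gauge theory of class~S~\cite{G12}, whose line operators are expected to be labeled by curves on the surface~\cite{DMO09} and to multiply by skein relations~\cite{GMN13}. A mathematical model for the algebra of line operators is the quantized $K$-theoretic Coulomb branch of Braverman, Finkelberg, and Nakajima~\cite{BFN18}.

Allegretti and Shan made this expectation into a precise conjecture for surfaces of genus at most one with boundary \cite[Conjecture~1.4]{AS24}. They proved it for spheres with three or four holes and for the torus with one hole. Allegretti, Kim, and Shan~\cite{AKS25} then proved it for all surfaces of genus zero, and left genus one and higher genus as open problems. In this paper we settle the genus one case and extend the statement to all genera.

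\subsection{The two algebras}
\label{sec:two}

Let $S=S_{g,n}$ be a compact connected oriented surface of genus~$g$ with $n\geq0$ boundary components and $2-2g-n<0$. Put
\[
\Bbbk=\Z[A^{\pm1},\lambda_1^{\pm1},\dots,\lambda_n^{\pm1}],\qquad q^{\frac12}=A^{-1}.
\]
The relative skein algebra $\Sk=\Sk_{A,\boldsymbol\lambda}(S)$ is the $\Bbbk$-algebra spanned by framed links in $S\times[0,1]$, modulo the Kauffman relations and the rule that a curve parallel to the $i$th boundary component equals $-(\lambda_i+\lambda_i^{-1})$.

Fix a pants decomposition $\{\gamma_e\}_{e\in E}$. Its dual graph $\Gamma$ has a trivalent vertex for each pair of pants, an edge for each $e\in E$, and a leg for each boundary component. The group $H^1(\Gamma;\Z_2)\cong\Z_2^g$ acts on $\Sk$: a class multiplies a link by the sign it takes on the image of the link in~$\Gamma$. The invariant subalgebra $\Sk^{\ev}=\Sk^{\Z_2^g}$ is spanned by the multicurves that meet every $\gamma_e$ an even number of times. In genus one this is the action predicted in~\cite{AS24}.

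The gauge group is $G=\mathrm{SL}_2(\C)^E$, the flavor group is $F=(\C^*)^n$, and $\widetilde G=G\times F$. Each edge or leg $e$ carries a representation $V_e=\C^2$. For an edge it is the standard representation of the corresponding factor of~$G$, and for the $i$th leg it has weights~$\lambda_i^{\pm1}$. The matter representation is
\[
M=\bigoplus_{\text{vertices}}V_a\otimes V_b\otimes V_c,
\]
where $a,b,c$ are the edges or legs at the vertex. If $M$ is of \emph{cotangent type}, meaning that $M\cong N\oplus N^*$, then the quantized Coulomb branch is the convolution algebra $K^{\widetilde G_\cO\rtimes\C^*}(\cR_{G,N})$ of~\cite{BFN18}. Our $K$-groups have integer coefficients; tensoring with~$\C$ gives those of~\cite{AS24}.

There are two situations in which $M$ is of cotangent type. If every vertex has a leg, which forces $g\leq1$, one takes for $N$ a weight line of one leg at each vertex, tensored with the other two factors. This is the setting of the conjecture. If $S=S_{2,0}$ and $\Gamma$ is the theta graph, one takes $N=\C^2\otimes\C^2\otimes\C^2$. In all other cases, a vertex without a leg contributes a self-dual irreducible summand of multiplicity one, so $M$ is not of cotangent type.

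\subsection{Statement of the results}

Our first theorem covers every case to which the construction of~\cite{BFN18} applies.

\begin{theorem}
\label{thm:A}
Suppose that $M\cong N\oplus N^*$ as a representation of $\widetilde G$. Then there is a $\Bbbk$-algebra isomorphism
\[
\Sk_{A,\boldsymbol\lambda}(S)^{\Z_2^g}\cong K^{\widetilde G_\cO\rtimes\C^*}(\cR_{G,N}).
\]
In particular, Conjecture~1.4 of~\cite{AS24} is true, and $\Sk_A(S_{2,0})^{\Z_2^2}$ is the quantized Coulomb branch of $(\mathrm{SL}_2^3,\ \C^2\otimes\C^2\otimes\C^2)$.
\end{theorem}

As in~\cite{AKS25}, it follows that these algebras are Grothendieck rings of monoidal categories of equivariant coherent sheaves. The new cases are $S_{1,n}$ for $n\geq2$ and~$S_{2,0}$.

In noncotangent type, commutative Coulomb branches have been constructed in~\cite{BDFRT22,T22}, but we know of no definition of the quantized $K$-theoretic algebra. In homology, Shen, Su, and Xiong~\cite{SSX26} define a quantization as the intersection of two localized algebras of cotangent type attached to Levi subgroups. Our representation $M$ always becomes of cotangent type on the Levi subgroups of semisimple rank one. In Definition~\ref{def:glue} we adapt their idea to $K$-theory and to any number of Levi subgroups. The resulting algebra $\cA(G,M)$ depends a priori on a \emph{gluing datum}. In cotangent type the trivial datum gives the algebra of~\cite{BFN18}.

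\begin{theorem}
\label{thm:B}
For every $S=S_{g,n}$ and every pants decomposition, gluing data exist, and for each of them there is a $\Bbbk$-algebra isomorphism
\[
\Sk_{A,\boldsymbol\lambda}(S)^{\Z_2^g}\cong\cA(G,M).
\]
Up to isomorphism, $\cA(G,M)$ depends only on $g$ and~$n$.
\end{theorem}

The last assertion is a form of the S-duality of~\cite{G12}. In cotangent type we also recover the whole skein algebra. Let $Z\cong\Z_2^g$ be the group of central elements of $G$ that act trivially on~$M$.

\begin{theorem}
\label{thm:C}
Let $S=S_{1,n}$ or $S_{2,0}$, with $\Gamma$ and $N$ as in Section~\ref{sec:two}. After adjoining square roots of the~$\lambda_i$, there is an algebra isomorphism
\[
\Sk_{A,\boldsymbol\lambda}(S)\cong K^{\widetilde G_\cO\rtimes\C^*}(\cR_{G/Z,N}),
\]
where the right hand side is regarded as an algebra of difference operators by localization.
\end{theorem}

\subsection{Method and remaining questions}

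Following~\cite{AS24,AKS25}, we realize both algebras by difference operators and compare leading terms. For the skein algebra we use the curve operators of March\'e and Paul~\cite{MP15} and of Detcherry and Santharoubane~\cite{DS25}. The new point is that no generating set is needed for either algebra. We match only two elements for each pants curve. These generate the even skein algebra up to denominators that are coprime to the roots of~$G$, and such denominators can be cancelled inside the Coulomb branch. This is related in spirit to the codimension two argument of \cite[Section~5]{BFN18} and the generation argument of~\cite{W19}.

Several questions remain open. In noncotangent type we do not realize $\cA(G,M)$ as a Grothendieck ring, and we have not compared its classical limit with the construction of~\cite{T22}. Our isomorphism matches intersection numbers with coweights, as predicted in~\cite{DMO09}, but we do not identify the canonical basis of Cautis and Williams~\cite{CW23}.

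\section{The skein algebra and difference operators}

In this section, we embed the skein algebra in an algebra of difference operators. The embedding is essentially that of~\cite{DS25}. We derive it again because we need exact information about the zeros and poles of its coefficients. For $S_{0,3}$ all algebras in our theorems equal~$\Bbbk$, so we assume from now on that $E\neq\emptyset$.

\subsection{Multicurves}

A \emph{multicurve} is a disjoint union of simple closed curves, none of them contractible or peripheral. The isotopy classes of multicurves form a $\Bbbk$-basis of $\Sk$; see~\cite{P99}. Let $\Lambda\subset\Z^E$ be the lattice of vectors $k$ with $k_a+k_b+k_c$ even at each vertex, where $k$ is extended by zero to the legs. Let $\Lambda^+=\Lambda\cap\Z_{\geq0}^E$.

By the Dehn--Thurston theorem~\cite{PH92}, multicurves correspond bijectively to pairs $(k,t)\in\Lambda^+\times\Z^E$ with $t_e\geq0$ whenever $k_e=0$. The multicurve $C(k,t)$ meets each pair of pants in a system of essential arcs that depends only on~$k$. In an annulus around $\gamma_e$ it consists of $k_e$ strands rotated by $t_e$ steps if $k_e>0$, and of $t_e$ copies of $\gamma_e$ if $k_e=0$. The algebra $\Sk^{\ev}$ is spanned by the $C(k,t)$ with $k\in2\Z^E$.

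\subsection{Difference operators}

Attach a variable $X_e$ to each edge, and put $X_e=\lambda_i$ if $e$ is the $i$th leg. Write $Y_e=X_e+X_e^{-1}$. Let $R=\Bbbk[X_e^{\pm1}:e\in E]$, and let $\hR$ be obtained from $R$ by adjoining $X_e^{1/2}$ for all edges and legs. Both rings are factorial, their units are signed monomials, and $\hR\cap\Frac R=R$. For a monomial $f$ in $q$ and the~$X_e$, and an integer~$r$, put
\[
\br{f}=f^{\frac12}-f^{-\frac12},\qquad \{r\}=q^r-q^{-r},\qquad \{r\}!=\{1\}\cdots\{r\}.
\]
For a set $J$ of edges or legs, let $\Delta_J$ be the multiplicative set generated by the $\br{q^{2j}X_e^2}$ with $j\in\Z$ and $e\in J$. We write $\Delta$ when $J$ consists of all edges and legs.

Let $\hD=\bigoplus_{k\in\Lambda}\Frac(\hR)\,\varpi^k$, with relations $\varpi^k\varpi^l=\varpi^{k+l}$ and $\varpi^kX_e^{1/2}=q^{k_e/2}X_e^{1/2}\varpi^k$. Let $\hD^{\ev}$ be the part with $k\in2\Z^E$, and let $\cD\subset\hD^{\ev}$ be the subalgebra with coefficients in $\Frac R$. We write $\varpi^k(f)$ for the shift of a function~$f$. Let $\alpha_e$ be twice the $e$th unit vector, and put $\tau_e=\varpi^{\alpha_e}$. A \emph{gauge transformation} of one of these algebras is an automorphism that fixes all coefficients and multiplies each $\varpi^k$ by a function.

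The Weyl group $W$ is generated by the involutions $w_e$, $e\in E$, where $w_e$ inverts $X_e^{1/2}$ and changes the sign of~$k_e$. Let $W_I$ be generated by the $w_e$ with $e\in I$, and let $W_k$ be the stabilizer of~$k$. Order $\Z^E$ lexicographically; this is a well-ordering of $\Z_{\geq0}^E$. The \emph{degree} of a nonzero operator is the largest $k$ for which $\varpi^k$ occurs in it. Leading terms and leading coefficients are defined accordingly.

Let $T\subset G$ be the diagonal torus. The weights of $T\times F$ on $M$ are the monomials $X_a^{\pm1}X_b^{\pm1}X_c^{\pm1}$. A \emph{polarization} is a multiset $N$ of weights which, together with their inverses, make up the weights of~$M$. For a weight $\chi$ and $k\in\Lambda$, define the integer $(\chi,k)$ by $\varpi^k(\chi)=q^{2(\chi,k)}\chi$. Put
\[
m_k^N=\prod_{\substack{\chi\in N\\(\chi,k)<0}}\ \prod_{j=0}^{-(\chi,k)-1}\br{q^{-2j-1}\chi},\qquad
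d_k^I=\prod_{e\in I}\prod_{j=0}^{k_e-1}\br{q^{2j}X_e^2},\qquad
\cB_N=\bigoplus_{k\in\Lambda}\hR[\Delta^{-1}]\,m_k^N\varpi^k.
\]
Here $d_k^I$ is defined when $k_e\geq0$ for $e\in I$, and we write $d_k=d_k^E$.

\begin{definition}
Let $\cS$ be $\Sk$ or $\Sk^{\ev}$. A $\Bbbk$-algebra homomorphism $\Phi:\cS\to\hD$ is \emph{$N$-standard} if the following hold.
\begin{enumerate}
\item $\Phi(\cS)\subset\cB_N$, and $\Phi(\gamma_e)=-Y_e$ for $e\in E$.
\item For each $k\in\Lambda^+$ occurring in $\cS$, the operators $\Phi(C(k,t))$ have degree~$k$. As $t$ varies, their leading coefficients form a $\Bbbk$-basis of $R^{W_k}\cdot u_km_k^N/d_k$, for some unit $u_k$ of~$\hR$.
\end{enumerate}
\end{definition}

Such a homomorphism is injective, and its image contains $R^W=\Bbbk[Y_e:e\in E]$. The leading coefficients of the elements of degree $k$ in its image are exactly the nonzero elements of $R^{W_k}u_km_k^N/d_k$.

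\subsection{Fusion rules}

Realize $S$ in the boundary of a handlebody $H=\Sigma\times[-1,1]$, where $\Sigma$ is an oriented ribbon graph around~$\Gamma$. The curves $\gamma_e$ bound the disks dual to the edges, and $\partial H\setminus S$ consists of one disk at the end of each leg. A coloring $\bc=(c_e)$ of the edges and legs by nonnegative integers is \emph{admissible} if, at each vertex with colors $a,b,c$, the first three of the numbers
\[
x=\tfrac12(b+c-a),\qquad y=\tfrac12(a+c-b),\qquad z=\tfrac12(a+b-c),\qquad s=\tfrac12(a+b+c)+1
\]
are nonnegative integers. In local calculations we use the same letter for an edge and its color.

Let $\Gamma_{\bc}$ be the graph $\Gamma$ with the Jones--Wenzl projector $P_{c_e}$ on each~$e$. For fixed colors on the legs, the admissible $\Gamma_{\bc}$ form a basis of the relative skein module of $H$ over $\mathbb{Q}(A)$; see \cite[Section~2]{DS25}. Attaching $S\times[0,1]$ to $H$ makes this a right module over the skein algebra. We use the following rules from~\cite{MV94}.

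\begin{enumerate}
\item[(F1)] An edge of color $r$ and a parallel strand fuse to an edge of color $r+1$ with coefficient~$1$, plus an edge of color $r-1$ with coefficient $-\{r\}/\{r+1\}$.
\item[(F2)] A bigon with sides of colors $1$ and $r'$ vanishes unless its two outer edges have the same color~$r$. It can then be erased, with the factor $1$ if $r'=r-1$ and the factor $-\{r+2\}/\{r+1\}$ if $r'=r+1$.
\item[(F3)] A projector kills caps and absorbs a crossing with a factor~$A^{\pm1}$. A half twist of the edges $r$ and $1$ gives the factor $(A^r)^{\pm1}$ at a vertex $(r,1,r+1)$, and the factor $(-A^{-r-2})^{\pm1}$ at a vertex $(r,1,r-1)$. A meridian around an edge of color $r$ gives $-(q^{r+1}+q^{-r-1})$.
\item[(F4)] Suppose a strand crosses the corner between $a$ and $b$ at a vertex $(a,b,c)$, and the colors beyond its endpoints are $a+\varepsilon$ and $b+\varepsilon'$. This triangle equals the vertex $(a+\varepsilon,b+\varepsilon',c)$ times
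\[
1,\qquad\frac{\{x\}}{\{b\}},\qquad\frac{\{y\}}{\{a\}},\qquad-\frac{\{z\}\{s\}}{\{a\}\{b\}}
\]
for $(\varepsilon,\varepsilon')=(+,+)$, $(+,-)$, $(-,+)$, $(-,-)$, respectively.
\end{enumerate}
The numerator in (F4) lists exactly those of $x,y,z,s$ that decrease in the move.

We evaluate functions at $\bc$ by setting $X_e^{1/2}=q^{(c_e+1)/2}$. Then $q^{2x+1}$, $q^{2y+1}$, $q^{2z+1}$, $q^{2s+1}$ are the values of the weights
\[
X_bX_c/X_a,\qquad X_aX_c/X_b,\qquad X_aX_b/X_c,\qquad X_aX_bX_c.
\]
Taken over all vertices, these weights form a polarization~$N_0$. Call $\bc$ \emph{deep} if all the numbers $x,y,z$ are sufficiently large. Deep colorings contain arbitrarily large boxes of even integers, so a rational function is determined by its values at them.

\subsection{A representation of the skein algebra}

\begin{lemma}
\label{lem:rep}
There is a $\Bbbk$-algebra homomorphism $\Phi^0:\Sk\to\hD$ such that, if $L$ is a link and $\Phi^0(L)=\sum_kf_k\varpi^k$, then $\Gamma_{\bc}\cdot L=\sum_kf_k(\bc)\Gamma_{\bc+k}$ for all deep~$\bc$. Its image lies in~$\cB_{N_0}$, and $\Phi^0(\gamma_e)=-Y_e$.
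\end{lemma}

\begin{proof}
Draw $L$ as a diagram on~$\Sigma$. We reduce $\Gamma_{\bc}\cup L$ by a procedure that does not depend on~$\bc$. Next to each crossing of $L$ with $\Gamma$, apply (F1), and remove the crossing by~(F3). Then resolve the remaining crossings and delete contractible circles. Each resulting diagram is crossingless. It consists of a subdivision of~$\Gamma$, some arcs of color~$1$ ending at the new vertices, and some noncontractible circles. Each segment of $e$ has color $c_e$ plus a constant.

The components of $\Sigma\setminus\Gamma$ are collars of pieces of $\partial\Sigma$, so each arc cuts off a disk. An arc with an innermost disk runs parallel to a path in the subdivided graph. Move one end of this arc along the path, past one vertex at a time, by fusing the arc with the next segment and collapsing the resulting triangle with~(F4). When the two ends are adjacent, erase the bigon by~(F2). When no arcs remain, use (F1) to turn a circle adjacent to $\Gamma$ into an arc, and continue.

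This expresses $\Gamma_{\bc}\cdot L$ as a finite sum of terms $f(\bc)\Gamma_{\bc+k}$ with $k\in\Lambda$. Each $f$ is a product of elements of $\Z[A^{\pm1}]$ and of coefficients from (F1)--(F4). Triangles are collapsed only at corners between two segments of~$\Gamma$. So all denominators have the form $\{c_e+\text{const}\}$, and all the coefficients lie in $\hR[\Delta^{-1}]$.

Fix one term, one vertex of the original graph, and one of its four numbers, say~$x$, with weight $\chi\in N_0$. During the procedure $x$ changes only through~(F4), by at most one at a time, and its total change is $(\chi,k)$. Whenever it drops from $r$ to $r-1$, the numerator acquires a factor~$\{r\}$. If $(\chi,k)<0$, it therefore acquires $\{x\}\{x-1\}\cdots\{x+(\chi,k)+1\}$, which is the contribution of $\chi$ to~$m_k^{N_0}$. Hence $f\in\hR[\Delta^{-1}]m_k^{N_0}$.

Since the $\Gamma_{\bc}$ are linearly independent, the functions $f_k$ are determined by the action of~$L$. So $\Phi^0$ respects the skein relations and products. By (F3), a meridian of the edge or leg $e$ maps to~$-Y_e$. For legs this is the boundary relation.
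\end{proof}

\begin{lemma}
\label{lem:top}
The operator $\Phi^0(C(k,t))$ has degree~$k$. Up to a unit of $\Z[A^{\pm1}]$, its leading coefficient is
\[
u_k\,m_k^{N_0}\prod_{k_e>0}X_e^{\pm t_e}\prod_{k_e=0}Y_e^{t_e},
\]
where the signs and the unit $u_k\in\hR$ do not depend on~$t$.
\end{lemma}

\begin{proof}
Each copy of $\gamma_e$ contributes~$-Y_e$, so we may ignore these components. Cut $H$ along two parallel disks for each edge, obtaining cylinders and balls. The disks of $e$ meet $\Gamma_{\bc}\cup C(k,t)$ in $c_e+k_e$ strands. Hence only those $\Gamma_{\bc+l}$ with $l_e\leq k_e$ for all $e$ can occur. Since $1-P_r$ is a combination of tangles that factor through fewer than $r$ strands, the term with $l=k$ is obtained by inserting $P_{c_e+k_e}$ in every disk. Each cylinder then becomes a multiple of a projector, and each ball becomes a multiple of a trivalent vertex.

Consider a cylinder with $k_e>0$. Increasing $t_e$ by one inserts a framed braid in which one strand travels once around the core cable. This braid has $2c_e$ crossings of the same sign with the cable, and its other crossings and kinks do not depend on~$\bc$. By (F3) it contributes $X_e^{\pm1}$ times a unit of $\Z[A^{\pm1}]$. For the same reason, sliding the endpoints of arcs around in the disks changes the answer only by a unit of~$\hR$.

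Now consider a ball. Its arcs are disjoint, so we may add them to the vertex one at a time. We may insert projectors after each step, since the final projectors absorb them. An arc that joins two different boundary circles contributes a unit, by the case $(+,+)$ of~(F4).

An arc with both ends on the circle of $c$ can be drawn running from the edge $c$ to the edge~$a$, once around~$a$, and back. By (F3), the turn around $a$ acts on the summands $a+1$ and $a-1$ of (F1) by $(A^{2a})^{\pm1}$ and $(A^{-2a-4})^{\pm1}$. If the turn is replaced by the identity, the arc becomes a cap, which $P_{c+2}$ kills. We may therefore subtract the second eigenvalue, and so replace the turn by a unit times $\{a+1\}P_{a+1}$. This leaves two successive triangles in the corner between $a$ and~$c$, with signs $(+,+)$ and $(-,+)$. They contribute $1$ and $\{z\}/\{a+1\}$. Thus the arc contributes a unit times~$\{z\}$, and it lowers $z$ by one.

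If $k_a,k_b,k_c$ satisfy the triangle inequalities, there are no such arcs, and the vertex contributes nothing to~$m_k^{N_0}$. Otherwise, say $r=\frac12(k_c-k_a-k_b)>0$. Then there are $r$ such arcs, and the other arcs leave $z$ unchanged. The ball contributes a unit times $\{z\}\cdots\{z-r+1\}$, which is the factor of $m_k^{N_0}$ belonging to this vertex.
\end{proof}

For a function $\Xi(\bc)$ that is a product of factorials and their inverses, the ratios $\Xi(\bc+k)/\Xi(\bc)$ are rational functions. Multiplying $\varpi^k$ by this ratio is a gauge transformation of~$\hD$, which we call \emph{conjugation by}~$\Xi$. Conjugation by $\prod_{e\in E}1/\{c_e\}!$ divides $\varpi^k$ by $d_k$ for $k\in\Lambda^+$.

Any polarization $N$ is obtained from $N_0$ by inverting some weights. Let $\varphi_N$ be conjugation by the product of the factorials $\{x\}!$, $\{y\}!$, $\{z\}!$, $\{s\}!$ that belong to the inverted weights. Comparing one weight at a time gives
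\begin{equation}
\label{eq:flip}
\varphi_N\bigl(m_k^{N_0}\varpi^k\bigr)=\pm m_k^N\varpi^k\qquad(k\in\Lambda).
\end{equation}
Let $\Phi_N$ be $\Phi^0$ followed by these two gauge transformations. Lemmas~\ref{lem:rep} and~\ref{lem:top} now give the following.

\begin{proposition}
\label{prop:standard}
For every polarization $N$, the homomorphism $\Phi_N:\Sk\to\hD$ is $N$-standard.
\end{proposition}

\subsection{Curves dual to the pants curves}

For each $e\in E$ we define an element $B_e\in\Sk^{\ev}$ and two functions $h_e,p_e\in R[\Delta_{\{e\}}^{-1}]$. Write $X=X_e$.

Suppose first that $e$ is not a loop. Let $a,b$ and $a',b'$ be the other edges or legs at its two ends, with $a$ and $a'$ on the same side of $e$ in~$\Sigma$. Some of them may coincide. Let $\beta_e$ be the curve that encircles the adjacent pair $a,a'$ in the four-holed sphere around~$e$, and put $B_e=-\beta_e$. Set
\[
(\mu_1,\dots,\mu_4)=\Bigl(X_aX_b,\ \frac{X_a}{X_b},\ X_{a'}X_{b'},\ \frac{X_{a'}}{X_{b'}}\Bigr),\qquad
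U=\frac{\prod_i\br{qX\mu_i}}{\br{X^2}\br{q^2X^2}},
\]
and
\begin{align}
p_e&=U\cdot\tau_e(w_eU)=\frac{\prod_i\br{qX\mu_i}\br{qX/\mu_i}}{\br{X^2}\br{q^2X^2}^2\br{q^4X^2}},\label{eq:p}\\
h_e&=qX_aX_{a'}+\frac1{qX_aX_{a'}}-U-w_eU
=\frac{Y_e(Y_aY_{b'}+Y_bY_{a'})-(q+q^{-1})(Y_aY_{a'}+Y_bY_{b'})}{\br{q^2X^2}\br{q^{-2}X^2}}.\label{eq:h}
\end{align}
The two expressions for $h_e$ agree. Indeed, both are invariant under $X\mapsto X^{-1}$ and vanish at $X=\infty$. Their only poles are simple poles at $X^2=q^{\pm2}$, and their residues at $X=\pm q^{-1}$ are equal.

Suppose next that $e$ is a loop, and let $b$ be the third edge or leg at its vertex. Let $\beta_e$ be the curve that runs parallel to the loop in~$\Sigma$, and put $B_e=\beta_e^2$. Writing $\varpi$ for the shift $X\mapsto qX$, set
\begin{equation}
\label{eq:loop}
o=\frac{\br{qX^2X_b}\br{qX^2/X_b}}{\br{X^2}\br{q^2X^2}},\qquad h_e=o+\varpi^{-1}(o),\qquad p_e=o\cdot\varpi(o).
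\end{equation}

In both cases, $h_e$ is $W$-invariant, and $p_e$ is nonzero and invariant under $w_f$ for all $f\neq e$.

\begin{lemma}
\label{lem:B}
For every polarization $N$ we have $\Phi_N(B_e)=\pi_e+h_e+\pi_e^-$, where $\pi_e=\pm m_{\alpha_e}^Nd_{\alpha_e}^{-1}\tau_e$ and $\pi_e^-$ is the multiple of $\tau_e^{-1}$ determined by $\pi_e\pi_e^-=p_e$.
\end{lemma}

\begin{proof}
Gauge transformations preserve the middle term and the product of the outer terms. By~\eqref{eq:flip}, it is enough to compute these for~$\Phi^0(B_e)$ and to check that its leading coefficient is $m_{\alpha_e}^{N_0}$. Write $c=c_e$, and index the basis vectors by this color only.

Suppose $e$ is not a loop. Let $\Theta$ be the operation on the adjacent cables $a,a'$ that joins them by a strand raising both colors by one, and then by a strand lowering both. Decompose the pair $a,a'$ into trivalent vertices $(a,a',r)$. By (F4), the operator $\{a+1\}\{a'+1\}\Theta$ acts on such a vertex by
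\[
-\bigl\{\tfrac12(a+a'-r)+1\bigr\}\bigl\{\tfrac12(a+a'+r)+2\bigr\}=q^{r+1}+q^{-r-1}-q^{a+a'+3}-q^{-a-a'-3}.
\]
By (F3), $B_e$ acts on it by $q^{r+1}+q^{-r-1}$. Hence
\[
B_e=\{a+1\}\{a'+1\}\Theta+q^{a+a'+3}+q^{-a-a'-3}.
\]

Now apply $\Theta$ to $\Gamma_c$, fusing each of the two strands with~$e$. Let $x,y,z,s$ and $x',y',z',s'$ be the numbers of the vertices $(a,b,c)$ and $(a',b',c)$. Abbreviate $[x+j]=\{x+j\}\{x'+j\}$, and similarly for $y,z,s$. By (F1) and (F4), the first strand changes $c$ to $c+1$ with coefficient~$1$, and to $c-1$ with coefficient $-[x]/(\{c\}\{c+1\})$. The second strand, multiplied by $\{a+1\}\{a'+1\}$, sends these two graphs to
\[
[z]\,\Gamma_{c+2}-\frac{[y+1][s+1]}{\{c+1\}\{c+2\}}\Gamma_c
\qquad\text{and}\qquad
[z+1]\,\Gamma_c-\frac{[y][s]}{\{c-1\}\{c\}}\Gamma_{c-2}.
\]
We have $U=[y+1][s+1]/(\{c+1\}\{c+2\})$ and $w_eU=[x][z+1]/(\{c\}\{c+1\})$. Therefore
\begin{equation}
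\label{eq:AW}
\Gamma_c\cdot B_e=[z]\,\Gamma_{c+2}+h_e\Gamma_c+\frac{[x][y][s]}{\{c-1\}\{c\}^2\{c+1\}}\Gamma_{c-2}.
\end{equation}
Here $[z]=m_{\alpha_e}^{N_0}$, and $[z]$ times the last coefficient evaluated at $c+2$ is~$p_e$.

If $e$ is a loop, its vertex has colors $(c,b,c)$. Then (F1) and (F4) give
\[
\Gamma_c\cdot\beta_e=\Gamma_{c+1}+\frac{\{y\}\{s\}}{\{c\}\{c+1\}}\Gamma_{c-1},
\]
that is, $\Phi^0(\beta_e)=\varpi+\varpi^{-1}(o)\,\varpi^{-1}$. Squaring gives the claim, since $m_{\alpha_e}^{N_0}=1$.
\end{proof}

\section{Quantized Coulomb branches and their gluing}

In this section, we collect the properties of quantized Coulomb branches that we need, and we define the algebra $\cA(G,M)$.

\subsection{Levi subgroups and localization}

For $I\subset E$, let $L_I\subset G$ be the Levi subgroup whose $e$th factor is $\mathrm{SL}_2$ for $e\in I$ and the diagonal torus otherwise. Its coweight lattice is $2\Z^E$, and its positive coroots are the $\alpha_e$ with $e\in I$. An \emph{$I$-polarization} is a representation $N$ of $L_I\times F$ with $N\oplus N^*\cong M$. Its weights form a $W_I$-stable polarization, which we also denote by~$N$.

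Let $\cO=\C[[\mathsf z]]$. The variety of triples $\cR_{L_I,N}$ consists of the pairs $([\mathsf g],v)$ with $[\mathsf g]\in\Gr_{L_I}$ and $v\in N_\cO\cap\mathsf gN_\cO$. We put
\[
\cA(L_I,N)=K^{(L_I\times F)_\cO\rtimes\C^*}(\cR_{L_I,N}).
\]
Here $\C^*$ acts through a finite cover, so that $\mathsf z$ has weight~$q^2$, the space $N$ has weight~$q$, and $K^{F\times\C^*}(\mathrm{pt})=\Bbbk$. This is the convention of \cite[Section~2(i)]{BFN18} and of the monopole formulas in~\cite{AS24}.

We recall the localization map. Restrict the equivariance to $T\times F\times\C^*$, and invert the pushforward along $\iota:\cR_{T,N}\to\cR_{L_I,N}$. Then push forward to the vector bundle with fibers $\mathsf gN_\cO$ and restrict to the zero section. Finally, send the class of the fixed point $\mathsf z^k\in\Gr_T$ to~$\varpi^k$, extending left $R$-linearly. The result is a ring homomorphism $\cA(L_I,N)\to\cD$. See \cite[Section~5]{BFN18}, and for $K$-theory \cite[Section~8]{FT19} and \cite[Section~2]{SSWX26}. These references use complex coefficients, which is enough because $\cD$ is torsion-free. The next proposition is standard; compare \cite[Section~6]{BFN18}.

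\begin{proposition}
\label{prop:K}
The localization map is injective. Its image, which we identify with $\cA(L_I,N)$, is graded by $(k_f)_{f\notin I}$ and has the following properties.
\begin{enumerate}
\item $\cA(T,N)=\bigoplus_{k\in2\Z^E}(\hR\,m_k^N\cap\Frac R)\varpi^k$, and $\cA(L_I,N)\subset\Delta_I^{-1}\cA(T,N)\subset\cB_N$.
\item Every $D\in\cA(L_I,N)$ is $W_I$-invariant, and the sum $D(1)$ of its coefficients lies in~$R$.
\item The degree $k$ of a nonzero element satisfies $k_e\geq0$ for $e\in I$. For such $k$, the leading coefficients that occur are the nonzero elements of
\[
\bigl(\hR\,m_k^N/d_k^I\cap\Frac R\bigr)^{W_I\cap W_k}.
\]
Each is attained by an element involving only those $\varpi^l$ with $|l_e|\leq k_e$ for $e\in I$ and $l_f=k_f$ for $f\notin I$.
\end{enumerate}
\end{proposition}

\begin{proof}
The grading comes from the connected components of $\Gr_{L_I}$. The structure sheaf of the fiber of $\cR_{T,N}$ over $\mathsf z^k$ maps to $\widetilde m_k\varpi^k$, where
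\[
\widetilde m_k=\prod_{\substack{\chi\in N\\(\chi,k)<0}}\ \prod_{j=0}^{-(\chi,k)-1}(1-q^{2j+1}\chi^{-1})
\]
is the Euler class of $\mathsf z^kN_\cO/(\mathsf z^kN_\cO\cap N_\cO)$. It equals $m_k^N$ up to a unit of~$\hR$. Each Iwahori orbit in $\Gr_{L_I}$ is a linear representation of the torus with weights of the form $q^{2j}X_e^{\pm2}$, $e\in I$. So the stabilizer of a point outside $\Gr_T$ lies in the kernel of such a character. By the localization theorem~\cite{Th92}, $\iota_*$ becomes an isomorphism after inverting $\Delta_I$ alone. This proves~(1).

Invariance in (2) follows from $L_I$-equivariance. The sum $D(1)$ is the equivariant Euler characteristic of the restriction of $D$ to the zero section. This restriction is a coherent class on a projective subvariety of $\Gr_{L_I}$, so $D(1)\in R$.

The $(L_I)_\cO$-orbits $\Gr^k$ are indexed by the $k$ with $k_e\geq0$ for $e\in I$. The fixed points in the closure of $\Gr^k$ are the $\mathsf z^l$ with $l$ as in~(3). Over $\Gr^k$ the variety of triples is a vector bundle, and $\Gr^k$ is an affine bundle over a partial flag variety. So the equivariant $K$-group of this stratum is $R^{W_I\cap W_k}$. Every class $f$ on the stratum extends to the part lying over the closure of~$\Gr^k$. By the localization sequence, every element of $\cA(L_I,N)$ is a finite sum of extensions of nonzero classes on distinct strata.

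In an extension of $f$, the coefficient of $\varpi^k$ can be computed on the open stratum. It is $f\widetilde m_k/\widetilde d_k$, where $\widetilde d_k=\prod_{e\in I}\prod_{j=0}^{k_e-1}(1-q^{-2j}X_e^{-2})$ is the Euler class of the tangent space of $\Gr^k$ at~$\mathsf z^k$. Both Euler classes are $W_I\cap W_k$-invariant, and $\widetilde d_k$ equals $d_k^I$ up to a unit. This proves (3) and injectivity.
\end{proof}

\subsection{Monopole operators}

The next lemma produces the counterparts of the elements~$B_e$. Its last step is a special case of the quasi-minuscule monopole formula of \cite[Section~2]{SSWX26}.

\begin{lemma}
\label{lem:monopole}
Let $N$ be an $I$-polarization and $e\in I$. There is $j\in\{0,1\}$ such that $U_e=(-qX_e)^jm_{\alpha_e}^N/d_{\alpha_e}$ lies in $\Frac R$, satisfies $U_e\cdot\tau_e(w_eU_e)=p_e$, and
\[
U_e\tau_e+h_e+(w_eU_e)\tau_e^{-1}\in\cA(L_I,N).
\]
\end{lemma}

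\begin{proof}
We first choose $j$ so that the first two assertions hold and $h_e+U_e+w_eU_e\in R$. Write $X=X_e$.

Suppose $e$ is not a loop. Since $N$ is $w_e$-stable, its weights involving $X$ are the $X^{\pm1}/\mu_i'$, where $(\mu_i')$ is obtained from $(\mu_i)$ by inverting some entries. Let $j$ be the parity of their number. We have $m_{\alpha_e}^N=\prod_i\br{qX\mu_i'}$, which lies in $R$ because $\prod_i\mu_i'$ is a square. The formula for $p_e$ follows from~\eqref{eq:p}, since $qX\cdot\tau_e(qX^{-1})=1$. The identities
\[
\br{qX\mu}+qX\br{qX/\mu}=(qX/\mu)^{\frac12}\br{q^2X^2},\qquad (qX)^2-1=qX\br{q^2X^2}
\]
show that the numerators of $U_e$ and $U$ are congruent modulo $\br{q^2X^2}$. Thus $U_e-U=f/\br{X^2}$ with $f\in R$. Since $(f-w_ef)/\br{X^2}\in R$, the claim follows from~\eqref{eq:h}.

Suppose $e$ is a loop. The weights of $N$ involving $X$ are $X^{\pm2}/\mu$, with $\mu=X_b$ or $X_b^{-1}$. Take $j=0$ and put $V=\br{qX^2\mu}/\br{X^2}$. Then
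\[
U_e=V\varpi(V)\in\Frac R,\qquad V\varpi(w_eV)=o,\qquad V+w_eV=(q\mu)^{\frac12}+(q\mu)^{-\frac12}.
\]
By~\eqref{eq:loop}, the formula for $p_e$ holds, and the operator in the lemma is the square of $V\varpi+(w_eV)\varpi^{-1}$. The sum of its coefficients is $q\mu+2+(q\mu)^{-1}\in R$.

In both cases $U_e$ is invariant under $w_f$ for $f\in I\setminus\{e\}$. By Proposition~\ref{prop:K}, the algebra $\cA(L_I,N)$ contains an operator $D=U_e\tau_e+h+(w_eU_e)\tau_e^{-1}$ with $h$ invariant under $W_I$ and $D(1)\in R$. Hence $h_e-h\in R^{W_I}$, and $R^{W_I}$ is contained in $\cA(L_I,N)$.
\end{proof}

\subsection{The noncotangent case}

For an $I$-polarization $N$, put $\cA_I(N)=\Delta_{E\setminus I}^{-1}\cA(L_I,N)$. This is a subalgebra of~$\cD$, because $\cA(L_I,N)$ is graded by $(k_f)_{f\notin I}$. A Coulomb branch for $(G,M)$ should be governed by $\cA_I(N)$ away from the roots outside~$I$. We require only that these local models share one abelian theory and one action of~$W$.

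\begin{definition}
\label{def:glue}
A \emph{gluing datum} consists of a partition of $E$ and, for each block~$I$, an $I$-polarization $N_I$ and a gauge transformation $\theta_I$ of~$\cD$, such that:
\begin{enumerate}
\item[(G1)] the algebra $\theta_I(\cA(T,N_I))$ does not depend on~$I$;
\item[(G2)] the involutions $\sigma_e=\theta_Iw_e\theta_I^{-1}$, where $I$ is the block of~$e$, commute with one another.
\end{enumerate}
The associated \emph{quantized Coulomb branch} is $\cA(G,M)=\bigcap_I\theta_I(\cA_I(N_I))$.
\end{definition}

If $M\cong N\oplus N^*$, then the datum with one block and $\theta_E=\mathrm{id}$ gives $K^{\widetilde G_\cO\rtimes\C^*}(\cR_{G,N})$. Data with two blocks give a $K$-theoretic analog of the definition in~\cite{SSX26}.

\begin{lemma}
\label{lem:exist}
A gluing datum exists for every partition of $E$ such that no vertex has all three of its half-edges in one block. In particular, one exists for the partition into singletons.
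\end{lemma}

\begin{proof}
Given a block $I$, choose at each vertex an edge or leg $b\notin I$. Let $N_I$ be the sum of the representations $X_b\otimes V_a\otimes V_c$. This is an $I$-polarization. Each vertex contributes an even number of factors to $m_{\pm\alpha_e}^{N_I}$, and its weights agree modulo squares. Hence $m_{\pm\alpha_e}^{N_I}\in R$.

Let $N$ be one of the~$N_I$, and put $\theta_I=\varphi_N\varphi_{N_I}^{-1}$. By~\eqref{eq:flip} we have $\theta_I(m_k^{N_I}\varpi^k)=\pm m_k^N\varpi^k$. So $\theta_I$ preserves~$\cD$, and (G1) holds. Put $r_e^\pm=m_{\pm\alpha_e}^N\tau_e^{\pm1}$. The involution $\sigma_e$ acts on coefficients as~$w_e$, fixes $r_f^\pm$ for $f\neq e$, and exchanges $r_e^+$ and $r_e^-$ up to sign. This implies~(G2).
\end{proof}

\section{Proofs of the theorems}

In this section, we compare the two algebras. We treat an arbitrary gluing datum first and then specialize to cotangent type.

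\subsection{Clearing and cancelling denominators}

Let $\Omega$ be the multiplicative set of nonzero elements of $R^W$ that are coprime in $\hR$ to every element of~$\Delta$. It contains all nonzero elements of $\Z[A^{\pm1}]$.

If a weight $\chi$ involves at least two of the variables~$X_e$, then $\br{q^j\chi}$ is coprime to~$\Delta$. Indeed, a divisor of $\br{q^{2i}X_e^2}$ involves, up to a unit, only $A$ and~$X_e$. On the other hand, $\br{q^j\chi}$ has unit coefficients as a Laurent polynomial in the square root of some other variable.

\begin{lemma}
\label{lem:clear}
Let $\Phi:\cS\to\hD$ be $N$-standard, and let $\cC\subset\Phi(\cS)$ be a subalgebra containing~$R^W$. Suppose that $\cC$ contains operators with leading terms $(\text{unit of }\hR)\cdot m_l^Nd_l^{-1}\varpi^l$, for a set of $l$ that generates the monoid of degrees of $\Phi(\cS)$. Then for each $D\in\Phi(\cS)$ there is $\omega\in\Omega$ with $\omega D\in\cC$.
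\end{lemma}

\begin{proof}
We use induction on the degree $k$ of~$D$. Put $\ell=u_km_k^N/d_k$, and write the leading coefficient of $D$ as $f\ell$ with $f\in R^{W_k}$. Some product of the given operators has degree~$k$. Its leading coefficient is $\delta\ell$ with $\delta\in R^{W_k}$.

In this product the shifted denominators $d_l$ multiply to~$d_k$. A weight involving only one variable pairs with all of $\Lambda^+$ with the same sign, so its factors multiply exactly to its contribution to~$m_k^N$. Hence $\delta$ divides a product of elements $\br{q^j\chi}$ in which $\chi$ involves at least two variables. Thus $\delta$ is coprime to~$\Delta$. Since $\Delta$ is $W$-stable up to sign, the norm $\omega_1=\prod_{w\in W}w(\delta)$ lies in~$\Omega$. Moreover $\omega_1/\delta\in R^{W_k}$.

If $D'\in\cC$ has degree $k$ and $k_e\neq0$, then the leading coefficient of $D'Y_e-q^{-k_e}Y_eD'$ is that of $D'$ multiplied by $(q^{k_e}-q^{-k_e})X_e$. These variables $X_e$ generate $R^{W_k}$ over~$R^W$. So there is a nonzero $\omega_2\in\Z[A^{\pm1}]$ such that $\omega_2(f\omega_1/\delta)\,\delta\ell$ is the leading coefficient of some $D''\in\cC$ of degree~$k$. Then $\omega_1\omega_2D-D''$ is zero or has smaller degree, and the induction hypothesis applies to it.
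\end{proof}

\begin{lemma}
\label{lem:cancel}
Let $N$ be an $I$-polarization, $D\in\cB_N$, and $\omega\in\Omega$. If $\omega D\in\cA_I(N)$, then $D\in\cA_I(N)$.
\end{lemma}

\begin{proof}
We may assume that $D$ is homogeneous for the grading by $(k_f)_{f\notin I}$. After multiplying by an element of $\Delta_{E\setminus I}$, we may also assume that $\omega D\in\cA(L_I,N)$. By Proposition~\ref{prop:K}(3), the possible degrees $k$ then form a well-ordered set, and we use induction on~$k$.

The leading coefficient of $\omega D$ is $fm_k^N/d_k^I$ with $f\in\hR$. Since $D\in\cB_N$, we have $f/\omega\in\hR[\Delta^{-1}]$. As $\omega$ is coprime to~$\Delta$, this forces $f/\omega\in\hR$. The leading coefficient of $D$ also lies in $\Frac R$ and is $W_I\cap W_k$-invariant, because $\omega\in R^W$. By Proposition~\ref{prop:K}(3), some homogeneous $D'\in\cA(L_I,N)$ has the same leading term as~$D$. By Proposition~\ref{prop:K}(1) we have $D-D'\in\cB_N$, so the induction hypothesis applies to $D-D'$.
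\end{proof}

\subsection{Surfaces of arbitrary genus}

\begin{theorem}
\label{thm:main}
For every gluing datum there is a $\Bbbk$-algebra isomorphism $\Psi:\Sk^{\ev}\to\cA(G,M)$. It sends $\gamma_e$ to $-Y_e$, and it sends $C(k,t)$ to an operator of degree~$k$.
\end{theorem}

\begin{proof}
We extend the $\theta_I$ and $\sigma_e$ to $\hD^{\ev}$. For an edge $f$ in the block~$J$, put $\rho_f=\theta_J(U_f\tau_f)$, where $U_f$ is given by Lemma~\ref{lem:monopole} for~$N_J$. That lemma says that
\begin{equation}
\label{eq:rho}
\rho_f\,\sigma_f(\rho_f)=p_f,\qquad \rho_f+h_f+\sigma_f(\rho_f)\in\theta_J(\cA_J(N_J)).
\end{equation}
The element $d_{\alpha_f}\rho_f$ generates, over~$R$, the $\tau_f$-component of the algebra in~(G1). Hence for every block $I$ we can write
\[
\theta_I^{-1}(\rho_f)=v_{I,f}\,r_{I,f},\qquad r_{I,f}=m_{\alpha_f}^{N_I}d_{\alpha_f}^{-1}\tau_f,
\]
with $v_{I,f}$ a unit of~$\hR$. If $f\in I$, then $v_{I,f}$ is $1$ or $-qX_f$.

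\emph{Step 1: $\sigma_e(\rho_f)=\rho_f$ for $e\neq f$.} Let $I$ be the block of~$e$. Since $w_e$ fixes $r_{I,f}$, we have $\sigma_e(\rho_f)=X_e^j\rho_f$, where $X_e^j=w_e(v_{I,f})/v_{I,f}$. By (G2), also $\sigma_e(\sigma_f\rho_f)=X_e^j\sigma_f(\rho_f)$. Applying $\sigma_e$ to the first equation in~\eqref{eq:rho} gives $w_e(p_f)=X_e^{2j}p_f$. As $p_f$ is $w_e$-invariant, $j=0$. In particular, $v_{I,f}$ does not involve~$X_e$.

\emph{Step 2: construction of $\Psi$.} Let $\pi_e$ be the leading term of $\Phi_{N_0}(B_e)$. For $e\neq f$, define a function $\kappa_{ef}$ by $\pi_e\pi_f=\kappa_{ef}\pi_f\pi_e$. Gauge transformations preserve this relation. So by Lemma~\ref{lem:B} it also holds for $r_{I,e}$ and~$r_{I,f}$, where $I$ is the block of~$e$. Now $v_{I,e}$ commutes with~$\tau_f$, and $v_{I,f}$ commutes with $\tau_e$ by Step~1. Hence $\rho_e\rho_f=\kappa_{ef}\rho_f\rho_e$.

Write $\rho_e=\eta_e\pi_e$ with $\eta_e\in\Frac\hR$. Comparing the two commutation relations shows that the operators $\eta_e\tau_e$ commute with one another. So $\tau_e\mapsto\eta_e\tau_e$ defines a gauge transformation of $\hD^{\ev}$. Let $\Psi$ be the restriction of $\Phi_{N_0}$ to $\Sk^{\ev}$, followed by this transformation. By Lemma~\ref{lem:B} and~\eqref{eq:rho},
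\[
\Psi(B_f)=\rho_f+h_f+\sigma_f(\rho_f).
\]
Put $\Psi_I=\theta_I^{-1}\Psi$. It differs from $\Phi_{N_I}$ by the gauge transformation that multiplies each $\tau_f$ by the unit $\pm v_{I,f}$. By Proposition~\ref{prop:standard}, $\Psi_I$ is $N_I$-standard. In particular, $\Psi$ is injective.

\emph{Step 3: the image of $\Psi$ lies in $\cA(G,M)$.} Fix a block~$I$. We claim that $\Psi_I(B_f)\in\cA_I(N_I)$ for all~$f$. For $f\in I$ this is~\eqref{eq:rho}. Let $f\notin I$. The algebra in (G1) contains $d_{\alpha_f}\rho_f$ and is $\sigma_f$-stable, so it also contains $\sigma_f(d_{\alpha_f}\rho_f)$. By Step~1 and~(G2), both elements are fixed by $\sigma_e$ for $e\in I$. Their images under $\theta_I^{-1}$ are therefore $W_I$-invariant multiples of $\tau_f^{\pm1}$ in $\cA(T,N_I)$. By Proposition~\ref{prop:K}(3), these images lie in $\cA(L_I,N_I)$. Since $d_{\alpha_f}$ and $w_f(d_{\alpha_f})$ are invertible in $\cA_I(N_I)$, and $h_f\in R^{W_I}[\Delta_{\{f\}}^{-1}]$, the claim follows.

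Let $\cC$ be the algebra generated by $R^W$ and the $\Psi_I(B_f)$. It lies in $\cA_I(N_I)$. It satisfies the hypothesis of Lemma~\ref{lem:clear}, because the $\alpha_f$ generate $2\Z_{\geq0}^E$. So every $D\in\Psi_I(\Sk^{\ev})$ satisfies $\omega D\in\cA_I(N_I)$ for some $\omega\in\Omega$. Since $D\in\cB_{N_I}$, Lemma~\ref{lem:cancel} gives $D\in\cA_I(N_I)$.

\emph{Step 4: surjectivity.} Let $D\in\cA(G,M)$ have degree~$k$. By Proposition~\ref{prop:K}(3), applied to every block, $k\in2\Z_{\geq0}^E$. The leading coefficients of $\Psi(\Sk^{\ev})$ in degree~$k$, together with zero, form a free $R^{W_k}$-module of rank one. Choose $D'\in\Psi(\Sk^{\ev})$ whose leading coefficient generates it. Let $\phi\in\Frac R$ be the ratio of the leading coefficients of $D$ and~$D'$. This ratio is unchanged by gauge transformations.

For each block $I$, both $\theta_I^{-1}(D)$ and $\theta_I^{-1}(D')$ lie in $\cA_I(N_I)$, and the leading coefficient of the latter is a unit times $m_k^{N_I}/d_k$. By Proposition~\ref{prop:K}(3), $\phi$ is $W_I\cap W_k$-invariant and lies in $\hR[\Delta_{E\setminus I}^{-1}]$. Elements of $\Delta_{\{e\}}$ and $\Delta_{\{f\}}$ are coprime for $e\neq f$, so the intersection of these rings over all blocks is~$\hR$. Hence $\phi\in R^{W_k}$. Some element of $\Psi(\Sk^{\ev})$ thus has the same leading term as~$D$. We subtract it and conclude by induction on~$k$.
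\end{proof}

\begin{corollary}
\label{cor:duality}
Up to $\Bbbk$-algebra isomorphism, $\cA(G,M)$ depends only on $g$ and~$n$.
\end{corollary}

\begin{proof}
Let $\overline S$ be the closed surface obtained by capping off~$S$. The curves $\gamma_e$ span a Lagrangian subspace of $H_1(\overline S;\Z_2)$, and $\Sk^{\ev}$ is spanned by the multicurves whose classes lie in it. The mapping classes of $S$ that fix the boundary act on $\Sk$ by $\Bbbk$-algebra automorphisms. They surject onto $\mathrm{Sp}_{2g}(\Z_2)$, which is transitive on Lagrangian subspaces.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}]
Theorem~\ref{thm:A} is Theorem~\ref{thm:main} for the gluing datum with one block, $N_E=N$, and $\theta_E=\mathrm{id}$. Theorem~\ref{thm:B} combines Lemma~\ref{lem:exist}, Theorem~\ref{thm:main}, and Corollary~\ref{cor:duality}.
\end{proof}

\subsection{The full skein algebra in genus one and two}

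Let $\Gamma$ be either a cycle with one leg at each vertex or the theta graph, and let $N$ be as in Section~\ref{sec:two}. The coweight lattice of $G/Z$ is~$\Lambda$. Put $\overline\cA=K^{\widetilde G_\cO\rtimes\C^*}(\cR_{G/Z,N})$. The proof of Proposition~\ref{prop:K} does not use the product. It therefore embeds $\overline\cA$ in $\bigoplus_{k\in\Lambda}\Frac(R)\varpi^k$, and gives properties (1)--(3) with $I=E$ and with $\Lambda$ in place of~$2\Z^E$. The exponents $l$ in (3) are congruent to $k$ modulo~$2$.

\begin{lemma}
The subspace $\overline\cA\subset\hD$ is closed under multiplication.
\end{lemma}

\begin{proof}
Identify $Z$ with the $2$-torsion of $T'=(\C^*)^g$, and let $G^+=(G\times T')/Z$, with $T'$ acting trivially on~$N$. The components of $\cR_{G^+,N}$ are indexed by $l\in\Z^g$. The component $l$ maps isomorphically onto the component $l\bmod2$ of $\cR_{G/Z,N}$. The groups $Z$ and $T'$ act trivially on these spaces. So $\overline\cA$ is graded both by components and by characters of~$Z$.

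It follows that, under localization, the convolution algebra of $(G^+,N)$ is spanned by the elements $\nu D\,\mathsf y^l$. Here $\nu$ is a character of~$T'$, the operator $\mathsf y^l$ is the shift operator on $T'$ belonging to~$l$, and $D\in\overline\cA$ is homogeneous of bidegree $(l\bmod2,\ \nu|_Z)$. The product of $\nu D\,\mathsf y^l$ and $\nu'D'\mathsf y^{l'}$ is a power of $q$ times $\nu\nu'DD'\mathsf y^{l+l'}$. It lies in the convolution algebra, so $DD'\in\overline\cA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Adjoin the $\lambda_i^{1/2}$ to $\Bbbk$, $R$, and both algebras. This does not change~$\hR$. Give $\Gamma$ its planar ribbon structure, with all legs outside the cycle in genus one. Let $\Phi$ be $\Phi_{N_0}$ followed by conjugation by
\[
\prod_{\text{vertices}}\{y\}!\quad\text{in genus one},\qquad\qquad(-1)^s\{x\}!\{y\}!\{z\}!\{s\}!\quad\text{in genus two}.
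\]
In genus one, $b$ denotes the leg at each vertex. By~\eqref{eq:flip}, $\Phi$ is $N$-standard.

For a cycle of $\Gamma$, let $\beta$ be the curve running parallel to it in~$\Sigma$, and let $k\in\Lambda^+$ be the indicator vector of the cycle. We compute the coefficient of $\Phi(\beta)$ that changes $c_e$ by $\varepsilon_e=\pm1$ along the cycle. If $\varepsilon_e=-1$, assign to $e$ a factor $-1/\{c_e\}$ from the triangle at each of its two ends. Together with (F1) and conjugation by $1/\{c_e\}!$, the edge $e$ then contributes $1/\br{X_e^{2\varepsilon_e}}$ for either sign. A vertex at which $\beta$ crosses the corner between $a$ and $c$ contributes the remaining factor
\[
1,\qquad-\{x\},\qquad-\{z\},\qquad-\{y\}\{s\}
\]
for $(\varepsilon_a,\varepsilon_c)=(+,+)$, $(+,-)$, $(-,+)$, $(-,-)$. In genus one, the last conjugation turns these into $\{y+1\}$, $-\{x\}$, $-\{z\}$, $-\{s\}$. These are the four values of $\br{qX_a^{\varepsilon_a}X_c^{\varepsilon_c}/X_b}$. In genus two, the two vertices contribute the squares of the displayed factors, and the last conjugation turns these into
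\[
-\{y+1\}\{s+1\},\qquad\{x\}\{z+1\},\qquad\{z\}\{x+1\},\qquad-\{y\}\{s\}.
\]
These are the four values of $-\br{qX_a^{\varepsilon_a}X_c^{\varepsilon_c}X_b}\br{qX_a^{\varepsilon_a}X_c^{\varepsilon_c}/X_b}$. (In genus two these operators are known from the work of Arthamonov and Shakirov~\cite{ArS19} and of Cooke and Samuelson~\cite{CS21}.) In both cases
\[
\Phi(\beta)=\pm\sum_{w\in W/W_k}w\bigl(m_k^Nd_k^{-1}\varpi^k\bigr),
\]
and $m_k^N$ lies in the enlarged ring~$R$. By properties (2) and~(3), $\Phi(\beta)\in\overline\cA$.

If $e$ is not a loop, then by~\eqref{eq:AW} the leading coefficient of $\Phi(B_e)$ is $[z][y+1]/d_{\alpha_e}$ in genus one and $-\{z\}\{x+1\}\{y+1\}\{s+1\}/d_{\alpha_e}$ in genus two. Each of these equals $\prod_i\br{qX_e\mu_i'}/d_{\alpha_e}$ with exactly two of the $\mu_i$ inverted. So $\Phi(B_e)$ is the operator of Lemma~\ref{lem:monopole} with $j=0$, and it lies in $\cA(G,N)\subset\overline\cA$. If $e$ is a loop, then $\Phi(B_e)=\Phi(\beta)^2\in\overline\cA$.

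The $\alpha_e$ and the indicator vectors of cycles generate~$\Lambda^+$. By Lemma~\ref{lem:clear}, every $D\in\Phi(\Sk)$ satisfies $\omega D\in\overline\cA$ for some $\omega\in\Omega$. The proof of Lemma~\ref{lem:cancel} uses only properties (1) and~(3), so it gives $D\in\overline\cA$. Finally, $u_km_k^N/d_k$ is then a $W_k$-invariant element of $\Frac R$ for every $k\in\Lambda^+$. By property~(3), the algebras $\Phi(\Sk)\subset\overline\cA$ have the same leading coefficients in every degree. Hence they are equal.
\end{proof}

\end{document}
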